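# Instance-optimal identity testing with the sharp constant

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how many samples are needed to test identity to a given distribution $P$ at distance $\varepsilon$ and error probability $\delta$. First, we give a polynomial-time tester that uses $1+o(1)$ times the minimum possible number of samples as $\delta\to0$. The $o(1)$ is uniform over all $P$, all support sizes, and all $\varepsilon$ bounded away from $1$. Second, we give a formula for the sample complexity that is tight up to absolute constants and has the same $\varepsilon$ in its upper and lower bounds. Its constant-$\delta$ case answers a COLT 2024 open problem of Canonne. Both results come from one convex relaxation and a theorem that rounds its feasible points to lower bounds against all testers.

## 1. Introduction

Let $P$ be a known distribution on a finite set $\Omega$, with nonzero probabilities $p_1\ge\dots\ge p_m$. A tester receives a fixed number of independent samples from an unknown distribution $Q$ on $\Omega$. It has *error at most $\delta$* if, with probability at least $1-\delta$, it accepts when $Q=P$ and rejects when
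$$\mathrm{TV}(P,Q)=\sum_i(p_i-q_i)_+\ge\varepsilon .$$
We assume that at least one such $Q$ exists and that $\delta\le1/3$. Let $n^*=n^*(P,\varepsilon,\delta)$ be the least number of samples for which such a tester exists. Put $L=\ln(1/\delta)$. The symbols $\lesssim$ and $\asymp$ hide absolute constants.

### Previous results

**Worst case.** For uniform $P$, and in the worst case over $P$, one has $n^*\asymp(\sqrt{mL}+L)/\varepsilon^2$ when $\varepsilon$ is bounded away from $1$ [Pan08, VV17, DGPP18].

**Individual instances, constant $\delta$.** Valiant and Valiant [VV17] proved upper and lower bounds of the form $1/\varepsilon+\|P^{-\max}_{-c\varepsilon}\|_{2/3}/\varepsilon^2$. Here the largest atom and a tail of mass $c\varepsilon$ are removed. The constant $c$ differs between the two bounds, and their ratio can be arbitrarily large. The bounds of Blais, Canonne and Gur [BCG19] have a similar mismatch. The local minimax rates of [BW19, CC22] determine the detectable distance up to a constant, which does not determine $n^*$. Canonne [Can24] posed a tight characterization as an open problem.

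**Sharp constants.** For uniform $P$, sharp constants are known in several asymptotic regimes [HM13, GP22, Kip26]. Gupta and Price [GP22] list non-uniform $P$, and the regime $n\asymp m/\varepsilon^2$ for uniform $P$, as open.

For non-uniform $P$, the strongest result I know is by Dang, McKelvie, Valiant and Wang [DMVW23]. They fix $P$, $\varepsilon$ and $k$, split every symbol into $s$ equal parts, draw $\mathrm{Poisson}(ks)$ samples, and let $s\to\infty$. They show that a *semilinear* test, which thresholds a sum $\sum_i f_i(X_i)$ over the counts $X_i$, has the optimal error exponent. In this limit no symbol remains heavy, and $L$, the sample size and the support size are all proportional. The limit is not uniform in the instance, and the case of a fixed sample size is only sketched.

### New results

**Theorem 1 (sharp constant).** There is a function $\rho=\rho(\delta)$, depending on nothing else and tending to $0$ as $\delta\to0$, with the following property. For every $P,\varepsilon,\delta$ there is a tester with error at most $\delta$ that uses at most
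$$(1+\rho)\,n^*+\rho L$$
samples. It is an OR of at most $2L$ semilinear tests. For rational inputs it is constructed in time polynomial in $n^*$ and the input length. Moreover, the number $\bar n$ defined by the convex programs in (4) below satisfies $|\bar n-n^*|\le\rho\,(n^*+L)$.

If $\varepsilon\le0.99$, then $n^*\gtrsim L$ by Lemma 1. The tester then uses $(1+o(1))n^*$ samples, uniformly over all instances. Here and below, $0.99$ can be any constant less than $1$.

For the second result, let $s\in[0,1]^m$ and define
$$\psi(\lambda,x)=\min\Big\{\lambda x^2,\ \frac{\lambda^2x^4}{1-x}\Big\},\qquad 
\Psi_n(s)=\frac{np_1s_1^2}{1-p_1+s_1}+\sum_{i\ge2}\psi(np_i,s_i),$$
with the conventions $\psi(\lambda,1)=\lambda$ and $0/0=0$.

**Theorem 2 (formula).**

(a) For all $P$, $\varepsilon$ and $\delta$,
$$n^*+L\ \asymp\ \Phi:=\sup\Big\{n>0:\ \Psi_n(s)\le L\text{ for some }s\text{ with }\sum_ip_is_i\ge\varepsilon\Big\}.$$
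In particular, $n^*\asymp\Phi$ if $\delta=1/3$ or if $\varepsilon\le0.99$.

(b) Suppose $m\ge2$ and $\varepsilon\le0.99$. For $\tau>0$ put
$$d(\tau)=\varepsilon-\sum_{i\ge2}\frac{p_i}{(1+\sqrt{p_i/\tau})^{2/3}},\qquad 
W(\tau)=\sum_{i\ge2}\min\{p_i^{2/3}\tau^{4/3},\ p_i^{3/2}\tau^{1/2}\}.$$
Then
$$n^*\ \asymp\ \inf_{\tau:\,d(\tau)>0}\left\{\sqrt{\frac{L}{W(\tau)}}+\frac{(1-p_1)L}{d(\tau)^2}+\frac{L}{d(\tau)}\right\}.$$

The exponent $2/3$ of [VV17] governs the atoms above $\tau$. The tail that [VV17] removes is governed by the exponent $3/2$.

**Examples** (with $\delta=1/3$).

* Let $P$ have one atom of mass $1/2$ and $k$ atoms of mass $1/(2k)$, as in Figure 2 of [DMVW23]. Then $n^*\asymp\sqrt k$ at $\varepsilon=0.49$ and $n^*\asymp1$ at $\varepsilon=0.51$. At $\varepsilon=1/2$, part (b) gives
$$n^*\asymp\inf_{0<\theta<1}\big\{\sqrt{k\theta}\,(1-\theta)^{-2}+\theta^{-2}\big\}\asymp k^{2/5}.$$
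* Let $p_i=1/(iH_m)$, where $H_m$ is the harmonic number. For $\tau=1/(jH_m)$ with $2\le j\le m$, we have $d=\varepsilon-(\ln(m/j)+O(1))/H_m$ and $W\asymp1/(jH_m^2)$. For fixed $\varepsilon\le0.99$ and large $m$, this gives $n^*\asymp m^{(1-\varepsilon)/2}\ln m$.

**Scope.** For fixed $\delta$ the results are tight only up to a constant factor. I have not optimized $\rho$ or the running time. The additive terms in $L$ matter only when $\varepsilon\to1$ and $\delta\to0$ together.

### Method

We relax the adversary's choice of $Q$ to a product prior that need only be normalized and $\varepsilon$-far in expectation. We also enumerate the directions in which the $K$ largest atoms move. If the relaxation has no cheap feasible point, separating hyperplanes give a tester (Section 3). The main step is the converse: a cheap feasible point yields true distributions, at distance at least $\varepsilon$, that defeat every tester (Section 5).

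Semilinear tests and product priors are central to [DMVW23], and such priors are classical in Ingster's theory [IS03]. Enumerating the largest items is borrowed from approximation schemes for knapsack. Beyond textbook facts, the only outside result used is Yu's thinning lemma, stated in Section 2.

## 2. The relaxation

Merge all symbols outside the support of $P$ into one symbol $0$, with $p_0=0$. This preserves distances from $P$, so testers for the domain $\{0,\dots,m\}$ also work on $\Omega$. The converse holds up to a factor $2$ in the error.

**Lemma 1.** If a tester on $\Omega$ has $n$ samples and error $\delta$, then $2\delta\ge(1-\varepsilon)^n$. There is also a tester on $\{0,\dots,m\}$ with $n$ samples and error at most $2\delta$.

*Proof.* Some $Q$ on $\Omega$ is at distance exactly $\varepsilon$ from $P$. Samples from $P$ and $Q$ can be coupled so that all of them agree with probability $(1-\varepsilon)^n$. This gives the inequality.

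Extend the tester by rejecting whenever symbol $0$ appears. Let $Q$ on $\{0,\dots,m\}$ be $\varepsilon$-far. If $q_i\ge p_i$ for some $i\ge1$, move the mass $q_0$ to $i$. This preserves the distance and does not lower the acceptance probability, which is therefore at most $\delta$. Otherwise $q_0\ge\varepsilon$, and the acceptance probability is at most $(1-\varepsilon)^n\le2\delta$. ∎

### Poisson facts

Write $\Pi_y$ for the Poisson law with mean $y$, or for the product law if $y$ is a vector. Write $D$ for relative entropy. Put
$$h(x,y)=D(\Pi_x\|\Pi_y)=x\ln\frac xy-x+y=\sup_t\{tx-(e^t-1)y\}.\tag{1}$$
This function is convex and homogeneous, hence subadditive. It satisfies $(\sqrt x-\sqrt y)^2\le h(x,y)\le(x-y)^2/y$. For a law $r$ on the nonnegative integers with mean $\nu$,
$$D(r\|\Pi_y)=D(r\|\Pi_\nu)+h(\nu,y).\tag{2}$$
For $X\sim\Pi_y$, Chernoff's bound gives $\Pr(|\sqrt X-\sqrt y|\ge t)\le2e^{-t^2}$. Hence
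$$\mathbb E\exp\big(\tfrac12(\sqrt X-\sqrt y)^2\big)\le3.\tag{3}$$
We also use the entropy inequality $\mathbb E_rf\le D(r\|\pi)+\ln\mathbb E_\pi e^f$.

**Thinning lemma** [Yu09, Lemma 1]. Let $X\sim r$ have finite mean $\nu$, and let $r^{(t)}$ be the law of $\mathrm{Binomial}(X,t)$, where $0<t<1$. Then $D(r^{(t)}\|\Pi_{t\nu})\le tD(r\|\Pi_\nu)$.

### Configurations

Fix an integer $K\ge1$ and a real $n>0$, and put $\lambda_i=np_i$. Coordinates $1\le i\le K$ are *heavy*, and coordinates $i>K$ are *light*.

A *configuration of size $n$* consists of a set $S$ of heavy coordinates and independent random pairs $(\mu_i,X_i)$ for $0\le i\le m$. The rate $\mu_i\ge0$ takes finitely many values, and the count $X_i$ is a nonnegative integer. We require that $\mu_0$ is deterministic and $X_0=0$.

The costs of coordinate $i$, assumed finite, are
$$a_i=D(\mathrm{Law}(X_i)\,\|\,\Pi_{\lambda_i}),\qquad b_i=\mathbb E\,D(\mathrm{Law}(X_i\mid\mu_i)\,\|\,\Pi_{\mu_i}),\qquad c_i=a_i+b_i.$$
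In particular $a_0=0$ and $b_0=\mu_0$. Informally, $\mu/n$ is a random alternative and $X$ is a data set meant to confuse the tester. The two costs measure how unlikely $X$ is under each hypothesis.

Put $A=\sum a_i$ and $B=\sum b_i$, and
$$Y=\sum_{i\in S}(\lambda_i-\mu_i)+\sum_{i>K}(\lambda_i-\mu_i)_+,\qquad M=\sum_{i\ge0}\mu_i,\qquad N=\sum_{i\geq 0}X_i.$$
Define
$$V_K(n)=\inf\{\max(A,B):\ \mathbb EY\ge\varepsilon n,\ \ \mathbb EM\ge n,\ \ \mathbb EN\ge n\}.$$
For each $S$, the costs are convex and the constraints are linear in $\mu_0$ and the laws of the other pairs. The number in Theorem 1 is
$$\bar n=\min\{n\in\mathbb Z_{\ge1}:\ V_K(n)>L+K+7\},\qquad K=\lceil\log_2L\rceil.\tag{4}$$

For a set $G$ of coordinates, let $\Lambda_G,M_G,N_G,a_G,b_G,c_G$ be the sums over $G$ of $\lambda_i,\mu_i,X_i,a_i,b_i,c_i$.

**Lemma 2.**

(a) We have $h(\mathbb EN_G,\Lambda_G)\le a_G$ and $h(\mathbb EN_G,\mathbb EM_G)\le b_G$. Consequently
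$$\big(\sqrt{\mathbb EM_G}-\sqrt{\Lambda_G}\big)^2\le2c_G,\qquad |\mathbb EM_G-\Lambda_G|\lesssim\sqrt{\Lambda_Gc_G}+c_G.$$

(b) $\mathbb E(\sqrt{N_G}-\sqrt{\Lambda_G})^2+\mathbb E(\sqrt{M_G}-\sqrt{\Lambda_G})^2\lesssim c_G+1$.

(c) $V_K(tn)\le tV_K(n)$ for $0<t<1$.

(d) For every $\kappa>0$ there is $C_\kappa$ with the following property. If nonnegative numbers satisfy $h(\nu,\lambda)\le a$ and $h(\nu,\mu)\le b$, and $c=a+b$, then
$$\nu-\lambda\le\kappa c+C_\kappa\sqrt{\lambda c},\qquad \mu-\lambda\le b+\kappa c+C_\kappa\sqrt{\lambda c}.$$

*Proof.* (a) Use (2), Jensen's inequality and subadditivity.

(b) The entropy inequality and (3) give $\mathbb E(\sqrt{N_G}-\sqrt{\Lambda_G})^2\lesssim a_G+1$. Applied conditionally on the rates, they give $\mathbb E(\sqrt{N_G}-\sqrt{M_G})^2\lesssim b_G+1$.

(c) Replace $(\mu_i,X_i)$ by $(t\mu_i,\mathrm{Binomial}(X_i,t))$. The constraints scale by $t$. By the thinning lemma and (2), each cost is multiplied by at most $t$.

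(d) Choose $\zeta\in(0,1)$ with $h(\zeta,1)\ge1/(1+\kappa)$. Then choose $T$ with $\zeta(\ln(\zeta T)-1)\ge1/\kappa$.

If $\nu\le T\lambda$, then $\nu-\lambda\le(1+\sqrt T)\sqrt{\lambda a}$. Otherwise $a\ge\nu(\ln T-1)\ge\nu/\kappa$.

If $\mu\le T\lambda$, then $\mu-\lambda\le(1+\sqrt T)\sqrt{2\lambda c}$. Suppose $\mu>T\lambda$. If $\nu\le\zeta\mu$, then $b\ge\mu/(1+\kappa)$. If $\nu>\zeta\mu$, then $a\ge\zeta\mu(\ln(\zeta T)-1)\ge\mu/\kappa$. ∎

## 3. From the relaxation to a tester

**Proposition 3.** Let $n$ be a positive integer. There is a procedure that either fails or outputs a tester with error at most $\delta$ and at most $n+\sqrt n$ samples. The tester is an OR of at most $2^K$ semilinear tests. The procedure does not fail if $V_K(n)>L+K+7$. For rational inputs it runs in time polynomial in $2^K$, $n$ and the input length.

*Proof.* Choose a rational $L_1\in[L+K+5,\,L+K+6]$.

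**Discretization.** Restrict the counts to $\{0,\dots,2n\}$ and $\mu_0$ to $[0,n]$. Restrict the other rates to the grid
$$\Gamma=\{0\}\cup\{n(1+1/n)^{-j}:0\le j\le j_0\},$$
where the last point is at most $e^{-L_1}/m$. A polynomially large $j_0$ suffices. The variables are $\mu_0$ and the probabilities $\Pr(\mu_i=y,X_i=x)$. These are set to zero when $y=0<x$.

Each of $A$ and $B-\mu_0$ is a sum of polynomially many terms $u\ln(u/v)$, with $u,v$ affine in the variables. In each sum, $\sum u=m$, $\sum v\le m$, and $u/v\le e^{\mathrm{poly}}$. Use the identity
$$u\ln(u/v)=\sup_{w>0}\{u(1+\ln w)-vw\}.$$
Restrict $w$ to a geometric progression with ratio $1+1/(4m)$, running from $1/(4m)$ to $e^{\mathrm{poly}}$. This loses at most $(u+v)/(4m)$ per term, hence at most $1/2$ in total. Rounding the coefficients down gives rational, convex, piecewise linear functions of polynomial description size with
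$$A-1\le\tilde A\le A,\qquad B-1\le\tilde B\le B.$$

**Separation.** Let $r=(r_1,\dots,r_m)$ denote the laws of the counts. Let $\mathcal C_0$ be the set of $r$ with $\tilde A\le L_1$. Let $\mathcal C_S$ be the set of $r$ arising from discretized configurations with set $S$ that satisfy the three constraints and $\tilde B\le L_1$.

These polytopes are projections of linear systems of polynomial size. If $V_K(n)>L+K+7$, then $\mathcal C_0\cap\mathcal C_S=\emptyset$ for every $S$. The procedure checks this disjointness, and fails if it does not hold. Otherwise, linear programming duality gives tables $f_{S,i}$ such that $\sum_i\mathbb E_{r_i}f_{S,i}$ is negative on $\mathcal C_0$ and positive on $\mathcal C_S$.

Put $F_S(x)=\sum_if_{S,i}(x_i)$. The tester rejects a count vector $x$ if $x_0>0$, or if $F_S(x)\ge0$ for some $S$. The first condition can be folded into any one of the semilinear tests.

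**Error under Poisson sampling.** We use an observation of Csiszár [Csi84]. If a product law $\bigotimes\pi_i$ is conditioned on an event $\mathcal E$, then the resulting marginals $r_i$ satisfy
$$\sum_iD(r_i\|\pi_i)\le\ln(1/\Pr\mathcal E).$$
This is superadditivity of relative entropy with respect to a product law.

Under $\Pi_\lambda$, apply this to $\mathcal E=\{N\le2n,\ F_S\ge0\}$. The conditional marginals are not in $\mathcal C_0$, so $\Pr\mathcal E\le e^{-L_1}$.

Now let $Q$ be $\varepsilon$-far, and take $S=\{1\le i\le K:q_i<p_i\}$. For $i\geq1$, round $nq_i$ down to $\mu_i\in\Gamma$. Put $\mu_0=n-\sum_{i\ge1}\mu_i$. These deterministic rates satisfy $Y\ge\varepsilon n$ and $M=n$. Let
$$\mathcal E=\{X_0=0,\ n\le N\le2n,\ F_S<0\}.$$
If $\Pi_\mu(\mathcal E)\ge e^{-L_1}$, the conditional marginals would lie in $\mathcal C_S$, which contradicts $F_S<0$. Hence $\Pi_\mu(\mathcal E)<e^{-L_1}$.

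Under $\Pi_{nQ}$, the probability of seeing a symbol whose rate was rounded to zero is at most $e^{-L_1}$. On the rest of $\mathcal E$, the likelihood ratio $\Pi_{nQ}/\Pi_\mu$ is at most $(1+1/n)^{2n}\le e^2$. Therefore $\Pi_{nQ}(\mathcal E)\le9e^{-L_1}$.

**Fixed sample size.** The tester draws $T$ from $\Pi_n$ conditioned on $[n,n+\sqrt n]$, and counts the first $T$ samples. This interval contains at least $\sqrt n$ integers. By Stirling's bound, each has probability at least $e^{-1}\Pi_n(n)\ge e^{-2}/\sqrt n$. So conditioning increases probabilities by a factor of at most $e^2$. The two errors are at most $2^Ke^{2-L_1}$ and $9e^{2-L_1}$, and both are at most $\delta$. ∎

## 4. The cost of one coordinate

The *deficit* of coordinate $i\geq1$ is $s_i=\mathbb E(\lambda_i-\mu_i)_+/\lambda_i\in[0,1]$. This section shows that, up to constants, a deficit $s$ costs $\psi(\lambda,s)$.

We need two elementary inequalities:
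$$\lambda s^2\le\psi(\lambda,s)+1,\tag{5}$$
$$\psi(\lambda,s+u(1-s))\lesssim\psi(\lambda,s)+\lambda(1-s)u^2\qquad(0\le u\le0.99).\tag{6}$$
For (5), the second branch of $\psi$ is the smaller one only when $\lambda s^2\le1-s$. For (6), put $s'=s+u(1-s)$. If $s\ge u$, then $s'\le2s$ and $1-s'\ge(1-s)/100$. If $s<u$, then $\psi(\lambda,s')\le4\lambda u^2$ and $1-s\ge1/100$.

**Lemma 4.** Every coordinate $i\ge1$ satisfies $\psi(\lambda_i,s_i)\lesssim c_i$.

*Proof.* Drop the index $i$.

**Case $\lambda<1$.** Let $\pi=\mathbb E\,\Pi_\mu$ and $H^2=\sum_x(\sqrt{\pi(x)}-\sqrt{\Pi_\lambda(x)})^2$. Convexity gives $b\ge D(\mathrm{Law}(X)\|\pi)$. Hence
$$c\ge-2\ln\sum_x\sqrt{\pi(x)\Pi_\lambda(x)}\ge H^2.$$
Next,
$$e^{-1}\lambda^2s^2\le\mathbb E[(\mu-\lambda)^2e^{-\mu}]=2\pi(2)-2\lambda\pi(1)+\lambda^2\pi(0).$$
The right side vanishes if $\pi$ is replaced by $\Pi_\lambda$. Also $|\pi(x)-\Pi_\lambda(x)|\le H^2+2H\sqrt{\Pi_\lambda(x)}$. Thus $\lambda^2s^2\lesssim c+\lambda\sqrt c$, and so $c\gtrsim\lambda^2s^4$.

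This proves the claim unless $\theta:=1-s\le1/256$. The claim is also trivial unless $c\le\lambda/100$. Assume both inequalities. Then $\pi(1)\ge(\sqrt{\lambda/e}-\sqrt c)^2\ge\lambda/4$.

Since $\mathbb E\min(\mu,\lambda)=\theta\lambda$, we have $\mathbb E[\mu;\mu\le\lambda]\le\theta\lambda$ and $\Pr(\mu>\lambda)\le\theta$. Hence $\mathbb E[\mu e^{-\mu};\mu>\lambda]\ge\lambda/8$, and in particular $\theta>0$. By Cauchy–Schwarz,
$$2\pi(2)\ge\frac{\lambda^2}{64\theta}.$$
It follows that $\pi(2)\ge4\Pi_\lambda(2)$. Therefore $c\ge\pi(2)/4\gtrsim\lambda^2/\theta$, as required.

**Case $\lambda\ge1$.** Put $\xi=\sqrt\mu-\sqrt\lambda$. Here $\psi\asymp\min(\lambda s^2,\lambda^2s^4)$ and $\lambda s^2\le4\,\mathbb E\xi^2$. It therefore suffices to prove $\mathbb E\xi^2\lesssim c+\sqrt c$.

We use a discrete Huber function (compare [GP22]). Let $x_0=\lceil4\lambda\rceil$ and $\lambda'=\mathbb E_{\Pi_\lambda}\min(X,x_0)$, so that $0\le\lambda-\lambda'\le\sqrt\lambda$. Define $f$ by
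$$f(x+1)-f(x)=\frac{\min(x,x_0)-\lambda'}{\lambda},\qquad\mathbb E_{\Pi_\lambda}f=0.$$
Up to an additive constant, $f(x)$ equals $(x-\lambda'-\frac12)^2/(2\lambda)$ for $x\le x_0$. Beyond $x_0$ it continues linearly, with slope in $[3,5]$. The additive constant is $O(1)$ by (3). Consequently, for an absolute constant $C$,
$$C^{-1}(\sqrt x-\sqrt\lambda)^2-C\le f(x)\le C(\sqrt x-\sqrt\lambda)^2+C.\tag{7}$$

Let $F(y)=\mathbb E_{\Pi_y}f$. Then $F(\lambda)=F'(\lambda)=0$ and $F''(y)=\Pi_y(X<x_0)/\lambda$. Thus $F$ is convex, and Markov's inequality gives $F''\ge1/(2\lambda)$ on $[0,2\lambda]$. It follows that $F(\mu)\ge\xi^2/4$.

Suppose a law $\pi$ satisfies $\mathbb E_\pi e^{|f|/C'}\le C'$ for a constant $C'$. Then $\ln\mathbb E_\pi e^{t(f-\mathbb E_\pi f)}\lesssim t^2$ for small $|t|$. Optimizing the entropy inequality over $t$ gives
$$|\mathbb E_rf-\mathbb E_\pi f|\lesssim D(r\|\pi)+\sqrt{D(r\|\pi)}.\tag{8}$$
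By (3) and (7), this applies to $\pi=\Pi_\lambda$. Hence $\mathbb Ef(X)\le O(a+\sqrt a)$.

Write $b(\mu)=D(\mathrm{Law}(X\mid\mu)\|\Pi_\mu)$. We have $(\sqrt X-\sqrt\lambda)^2\ge\xi^2/2-(\sqrt X-\sqrt\mu)^2$. So (3), (7) and the entropy inequality give
$$\mathbb E[f(X)\mid\mu]\ge\frac{\xi^2}{2C}-O(1+b(\mu)).$$
If $\xi^2$ exceeds a large enough absolute constant, this is at least $\xi^2/(4C)-O(b(\mu))$. Otherwise (8) applies to $\Pi_\mu$, and gives
$$\mathbb E[f(X)\mid\mu]\ge\xi^2/4-O\big(b(\mu)+\sqrt{b(\mu)}\big).$$
Averaging over $\mu$ yields $\mathbb E\xi^2\lesssim a+\sqrt a+b+\sqrt b$. ∎

The converse uses the symmetric prior of [Pan08] for small deficits. For large deficits it uses a sparse prior, similar to the one in [CC22].

**Lemma 5.** Let $\Lambda=\sum_{i>K}\lambda_i$. Let $s_i\in[0,1]$ for $i>K$, and let $y\ge0$. The light coordinates and $\mu_0$ can be chosen so that:

* coordinate $i$ has deficit $s_i$ and $\mathbb EX_i=\mathbb E\mu_i$;
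* $\mu_0+\sum_{i>K}\mathbb E\mu_i=\Lambda+y$;
* $c_0+\sum_{i>K}c_i\lesssim\sum_{i>K}\psi(\lambda_i,s_i)+y^2/(\Lambda+y)$.

*Proof.* If $y\ge\Lambda$, put $y$ into $\mu_0$ and set $u=0$. Otherwise set $u=y/\Lambda<1$. It suffices to make each light coordinate supply expected rate $\lambda'=(1+u)\lambda$, possibly through $\mu_0$, at cost $O(\psi(\lambda,s)+\lambda u^2)$.

*If $s\le1/2$,* let $\mu$ be uniform on $\{\lambda(1-2s),\ \lambda(1+2s+2u)\}$, and let $X\mid\mu\sim\Pi_\mu$. Then $b=0$. A direct calculation gives
$$1+\chi^2(\mathrm{Law}(X)\|\Pi_{\lambda'})=\cosh v,\qquad v=\lambda^2(2s+u)^2/\lambda'\le8\lambda s^2+2\lambda u^2.$$
By (2), $a\le\ln\cosh v+\lambda u^2\le\min(v,v^2)+\lambda u^2$, which is small enough.

*If $s>1/2$ and $2\lambda\ge\theta:=1-s$,* take $\mu=X=0$ and add $\lambda'$ to $\mu_0$. The cost is $\lambda+\lambda'\lesssim\psi(\lambda,s)$.

*If $s>1/2$ and $2\lambda<\theta$,* take $\mu=\lambda'/\theta$ with probability $\theta$, and $\mu=0$ otherwise. Let $X\mid\mu\sim\mathrm{Bernoulli}(\mu)$. Since $D(\mathrm{Bernoulli}(v)\|\Pi_v)\le v^2$, we get $b\le\lambda'^2/\theta$ and $a\le\lambda'^2+\lambda u^2$. In this case $\lambda^2/\theta\lesssim\psi(\lambda,s)$. ∎

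## 5. Rounding

In this section $L$ is a free parameter.

**Proposition 6.** For every $\eta\in(0,1)$ there is $K_0(\eta)$ with the following property. Let $K,L\ge K_0$ and $n\ge\eta L$. Suppose a configuration of size $n$ satisfies
$$A,B\le L,\qquad\mathbb EY\ge\varepsilon n,\qquad\mathbb EM\ge n.$$
Put $n_0=\min(n,\mathbb EN)$. Then every tester with at most $n_0-\eta n$ samples has error at least $e^{-(1+\eta)L}$.

*Proof.* Fix $\eta$, and take an arbitrary sequence of such instances with $\min(K,L)\to\infty$. All other data, including $P$ and $\varepsilon$, may vary along the sequence. It suffices to show that the conclusion eventually holds. Asymptotic notation refers to this sequence.

Put $\gamma=\min(K,L)^{-1/10}$, so that $\gamma\to0$ and $1/\gamma=o(L)$. For light coordinates put $Z_i=\min(\lambda_i,\mu_i)$, so that $\mathbb EZ_i=\lambda_i(1-s_i)$. Using the initial configuration, define
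$$\Lambda=\sum_{i>K}\lambda_i,\qquad z=\sum_{i>K}\mathbb EZ_i,\qquad\sigma_Y=\min(z,\sqrt{zL}),\qquad\sigma_M=\sqrt{\Lambda L}+L.$$
If $z=0$, the $Z_i$ remain zero wherever they are used below, and we read $Z_i/z$ as $0$.

We first create slack of order $\sigma_Y$ in $Y$ and of order $\sigma_M$ in $M$. We then make all fluctuations smaller than this slack.

### Step 1. Create slack

Let $u=\frac12\min(1,\sqrt{L/z})$, with $u=\frac12$ if $z=0$. For light $i$ put $s_i'=s_i+u(1-s_i)$. By Lemma 4 and (6),
$$\sum_{i>K}\psi(\lambda_i,s_i')\lesssim L+zu^2\lesssim L,\qquad\sum_{i>K}\lambda_i(s_i'-s_i)=\sigma_Y/2.$$
By Lemma 2(a), $\mu_0+\sum_{i>K}\mathbb E\mu_i\le\Lambda+O(\sigma_M)$.

Apply Lemma 5 with deficits $s_i'$ and with $y$ a large constant multiple of $\sigma_M$. This gives a second choice of the light coordinates and of $\mu_0$. It costs $O(L)$, raises $\mathbb EY$ by $\sigma_Y/2$, and raises $\mathbb EM$ by at least $\sigma_M$.

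Independently in each light coordinate, use the second law with probability $\omega$ and the original law otherwise. Replace $\mu_0$ by the corresponding convex combination. Take $\omega$ to be a small constant multiple of $\eta$. By convexity of the costs,
$$A,B\le(1+\tfrac\eta2)L,\quad\ \mathbb EY\ge\varepsilon n+\tfrac\omega2\sigma_Y,\quad\ \mathbb EM\ge n+\omega\sigma_M,\quad\ \mathbb EN\ge n_0-\tfrac\eta2n.\tag{9}$$
We still have $\sum_{i>K}\mathbb EZ_i\le z$.

Call a loss *negligible* if it is $o(L)$ for a cost, $o(\sigma_Y)$ for $Y$, $o(\sigma_M)$ for $M$, or $o(n)$ for $N$. Note that $L\le\sigma_M$ and $L=O(n)$.

### Step 2. Remove influential random rates

Call a coordinate *plain* if its rate is deterministic and its count is Poisson, possibly with a different mean. Coordinate $0$ is plain. Make each heavy coordinate plain while keeping $\mathbb E\mu_i$ and $\mathbb EX_i$. By Lemma 2(a), this preserves (9).

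Give each light coordinate the weight $v_i=c_i/L+\mathbb EZ_i/z$. The weights sum to at most $4$. Let $I=\{i>K:v_i>\gamma\}$, so $|I|\le4/\gamma$. We will make the coordinates of $I$ plain at negligible loss. Assume $I$ is nonempty, and put
$$\lambda_*=\lambda_{K+1}\le n/K,\qquad\Delta=K^{1/16}\sqrt{\lambda_*L}.$$
Then $\Delta=o(n)$. Since $\Lambda_I\le4\lambda_*/\gamma\le4K^{1/10}\lambda_*$, we also have $\sqrt{\Lambda_IL}=o(\Delta)$.

Apply Lemma 2(a), and then Lemma 2(d) with $\kappa$ arbitrarily small. This gives
$$\mathbb EM_I\le\Lambda_I+b_I+o(L+\Delta),\qquad\mathbb EN_I\le\Lambda_I+o(L+\Delta).\tag{10}$$
By Cauchy–Schwarz, (5) and Lemma 4, the current deficits satisfy
$$\sum_{i\in I}\lambda_is_i\lesssim\sqrt{\Lambda_I(L+|I|)}=o(\Delta).\tag{11}$$

In both cases below, we add $b_I$ to $\mu_0$ and replace the coordinates of $I$ by coordinates with $b_i=0$. This leaves $B$ unchanged.

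**Case 1: $\lambda_*\le K^{-1/4}L$.** Here $\Lambda_I$ and $\Delta$ are $o(L)$. Set $\mu_i=X_i=0$ on $I$. Then $A$ rises by at most $\Lambda_I$, and $\mathbb EY$ does not fall. By (10), the losses in $\mathbb EM$ and $\mathbb EN$ are $o(L)$.

**Case 2: $\lambda_*>K^{-1/4}L$.** Set $\mu_i=\lambda_i$ and $X_i\sim\Pi_{\lambda_i}$ on $I$. By (10) and (11), this loses $o(\Delta)$ in $\mathbb EY$, and $o(L+\Delta)$ in $\mathbb EM$ and $\mathbb EN$. We compensate by using the heavy coordinates to gain $\Delta$ in both $Y$ and $M$.

Regard $S$ and its complement among the heavy coordinates as two cells. Describe a cell by its totals $(\hat\lambda,\hat\nu,\hat\mu)$ of $\lambda_i$, $\mathbb EX_i$ and $\mu_i$. Share $\hat\nu$ and $\hat\mu$ within each cell in proportion to $\lambda_i$. The costs of a cell become $h(\hat\nu,\hat\lambda)$ and $h(\hat\nu,\hat\mu)$, which are no larger than before.

If $\hat\lambda/L\to\infty$, then costs of $O(L)$ force $\hat\nu,\hat\mu=\hat\lambda+O(\sqrt{\hat\lambda L})$. In that range, Taylor's formula gives
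$$h(\hat\nu,\hat\lambda)=\frac{(\hat\nu-\hat\lambda)^2}{2\hat\lambda}+o(L),\qquad h(\hat\nu,\hat\mu)=\frac{(\hat\nu-\hat\mu)^2}{2\hat\lambda}+o(L).\tag{12}$$

One cell has at least $K/2$ elements. Move its $k=\lfloor\sqrt K\rfloor$ lightest elements to the other cell, keeping $\hat\nu-\hat\lambda$ and $\hat\mu-\hat\lambda$ fixed in both cells. This preserves $Y$, $M$ and $\mathbb EN$. The donor loses an $o(1)$ fraction of its mass, so by (12) its costs change by $o(L)$. The recipient's costs do not rise, because $h(x+w,y+w)\le h(x,y)$.

Both cells now have $\hat\lambda\ge k\lambda_*$. Hence $\hat\lambda/L\to\infty$ and $\Delta=o(\sqrt{\hat\lambda L})$. Lower $\hat\mu$ by $\Delta$ in the cell $S$, and raise it by $2\Delta$ in the other cell. By (12), the costs change by $o(L)$. Both $Y$ and $M$ rise by $\Delta$, as required.

In either case, (9) still holds up to negligible losses.

### Step 3. Condition away large jumps

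**Blocks.** Group the light coordinates outside $I$ greedily into $O(1/\gamma)$ *light blocks*, each of weight at most $2\gamma$.

All other coordinates are plain. Split each of them into $J=\lceil1/\gamma\rceil$ independent plain copies, dividing $\lambda_i$, $\mu_i$ and $\mathbb EX_i$ by $J$. The $j$-th copies form the $j$-th *plain block*. Total costs do not change, and summing the copies recovers the original counts.

We now have $O(1/\gamma)$ independent blocks $G$, each with $c_G\lesssim\gamma L$. Let $R$ be the law of the whole configuration. Let $\lambda^G,\mu^G,X^G$ be the vectors indexed by $G$. Define
$$\ell_G^P=\ln\frac{R(X^G)}{\Pi_{\lambda^G}(X^G)},\qquad\ell_G^Q=\ln\frac{R(X^G\mid\mu^G)}{\Pi_{\mu^G}(X^G)}.$$
Their means are $a_G$ and $b_G$. Each satisfies $\mathbb Ee^{-\ell}\le1$, so its negative part has mean at most $1$. Put $\ell^P=\sum_G\ell_G^P$ and $\ell^Q=\sum_G\ell_G^Q$.

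Let $Z_G=\sum_{i\in G}Z_i$ for light blocks, and $Z_G=0$ for plain blocks. Define
$$U_G=|\ell_G^P|+|\ell_G^Q|+(\sqrt{N_G}-\sqrt{\Lambda_G})^2+(\sqrt{M_G}-\sqrt{\Lambda_G})^2+LZ_G/z.$$
By Lemma 2(b), $\mathbb EU_G\lesssim\gamma L$. So the event $\mathcal B_G=\{U_G>\sqrt\gamma L\}$ has probability $\theta_G\lesssim\sqrt\gamma$.

Let $R'$ be $R$ conditioned on no $\mathcal B_G$ occurring. Write $\mathbb E'$ and $\mathrm{Var}'$ for its expectation and variance. The blocks remain independent under $R'$. The conditioning event has probability at least $e^{-O(1/\sqrt\gamma)}=e^{-o(L)}$.

**Fluctuations of $\ell^P,\ell^Q,M,N$.** Outside $\mathcal B_G$, the squares of $\ell_G^P$ and $\ell_G^Q$ are at most $\sqrt\gamma L\,U_G$. The squares of $M_G-\Lambda_G$ and $N_G-\Lambda_G$ are $O((\Lambda_G+\sqrt\gamma L)U_G)$. Summing over blocks gives
$$\begin{aligned}
\sum_G\mathbb E'\big[(\ell_G^P)^2+(\ell_G^Q)^2\big]&\lesssim\sqrt\gamma L^2=o(L^2),\\
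\sum_{G\text{ light}}\mathbb E'(M_G-\Lambda_G)^2&\lesssim\gamma\Lambda L+\sqrt\gamma L^2=o(\sigma_M^2),\\
\sum_G\mathbb E'(N_G-\Lambda_G)^2&\lesssim\gamma nL+\sqrt\gamma L^2=o(n^2).
\end{aligned}\tag{13}$$
On plain blocks $M_G$ is constant. So all four standard deviations are negligible.

**Means of $\ell^P,\ell^Q,M,N$.** For any function $T_G$ of block $G$,
$$\mathbb E'T_G-\mathbb ET_G=\theta_G\,\mathbb E'T_G-\mathbb E[T_G;\mathcal B_G].\tag{14}$$
We have $\sum_G\theta_G^2=O(1)$. By Cauchy–Schwarz, for each variable in (13) the terms $\theta_G\mathbb E'T_G$ have a negligible sum. It remains to bound the last term of (14).

Put
$$\alpha_G=1+\mathbb E[|\ell_G^P|;\mathcal B_G],\qquad\beta_G=1+\mathbb E[|\ell_G^Q|;\mathcal B_G],\qquad\beta=\sum_G\beta_G.$$
Then $\sum_G(\alpha_G+\beta_G)=O(L)$. Also $\mathbb E[\ell_G^P;\mathcal B_G]\ge-1$ and $\mathbb E[\ell_G^Q;\mathcal B_G]\ge\beta_G-3$. Hence
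$$\mathbb E'\ell^P\le A+o(L),\qquad\mathbb E'\ell^Q+\beta\le B+o(L).\tag{15}$$

For every real $t$, the definition of $\ell_G^Q$ gives
$$\mathbb E\exp\big(tN_G-(e^t-1)M_G-\ell_G^Q\big)\le1.$$
Apply Jensen's inequality conditionally on $\mathcal B_G$, use $\theta_G\ln(1/\theta_G)\le1$, and optimize over $t$ using (1). Do the same with $\ell_G^P$ and $\Lambda_G$. We obtain
$$h\big(\mathbb E[N_G;\mathcal B_G],\,\mathbb E[M_G;\mathcal B_G]\big)\le\beta_G,\qquad h\big(\mathbb E[N_G;\mathcal B_G],\,\theta_G\Lambda_G\big)\le\alpha_G.$$

Sum these inequalities using subadditivity, and apply Lemma 2(d). Over the light blocks, $\sum\theta_G\Lambda_G=o(\Lambda)$. Over all blocks, $\sum\theta_G\Lambda_G=o(n)$. Therefore
$$\sum_{G\text{ light}}\mathbb E[M_G-\Lambda_G;\mathcal B_G]\le\beta+o(\sigma_M),\qquad\sum_G\mathbb E[N_G-\Lambda_G;\mathcal B_G]\le o(n).$$
By (14),
$$\mathbb E'M+\beta\ge\mathbb EM-o(\sigma_M),\qquad\mathbb E'N\ge\mathbb EN-o(n).\tag{16}$$
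So conditioning may remove rate $\beta$, but by (15) it saves the same amount of cost. Step 4 puts this rate on symbol $0$.

**The distance $Y$.** The variable $Y$ is a constant minus $\sum_GZ_G$. We claim that
$$\mathrm{Var}\,Z_i\lesssim(c_i+1)\,\mathbb EZ_i.$$
If $s_i\le1/2$, then $\lambda_i\le2\mathbb EZ_i$ and $\mathrm{Var}\,Z_i\le4\lambda_i\mathbb E(\sqrt{\mu_i}-\sqrt{\lambda_i})^2$, so Lemma 2(b) applies. If $s_i>1/2$, then $\mathrm{Var}\,Z_i\le\lambda_i\mathbb EZ_i$, and $\lambda_i\lesssim c_i+1$ by (5) and Lemma 4. This proves the claim.

It follows that $\sum_G\mathrm{Var}\,Z_G\lesssim\gamma Lz$. Also $Z_G\le\sqrt\gamma z$ outside $\mathcal B_G$. These two facts give
$$\mathrm{Var}'\,Y\lesssim\min(\gamma Lz,\sqrt\gamma z^2)=o(\sigma_Y^2).$$
By nonnegativity of $Z_G$ and by Cauchy–Schwarz,
$$\mathbb E'Z_G-\mathbb EZ_G\le2\min\big\{\theta_G\mathbb EZ_G,\ \sqrt{\theta_G\mathrm{Var}\,Z_G}\big\}.$$
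Since $\sum_G\theta_G\lesssim\gamma^{-1/2}$, summing gives
$$\mathbb EY-\mathbb E'Y\le O\big(\min(\sqrt\gamma z,\ \gamma^{1/4}\sqrt{Lz})\big)=o(\sigma_Y).\tag{17}$$

### Step 4. Change of measure

Combine (9) and (15)–(17) with Chebyshev's inequality. Eventually, with $R'$-probability at least $1/2$, all of the following hold:
$$\ell^P\le L_2,\qquad\ell^Q+\beta\le L_2,\qquad Y\ge\varepsilon n,\qquad M+\beta\ge n,\qquad N\ge n_0-\eta n,$$
where $L_2=(1+3\eta/4)L$. Call this event $\mathcal G$. Then $R(\mathcal G)\ge e^{-o(L)}$.

Let $\mu$ be a rate vector that occurs in $\mathcal G$. Add $\beta$ to the rate of symbol $0$ to obtain $\mu^+$, and let $Q_\mu=\mu^+/(M+\beta)$, with copies merged. This is a probability distribution. Its mass at each $i\ge1$ is at most $\mu_i/n$. Hence
$$\mathrm{TV}(P,Q_\mu)\ge Y/n\ge\varepsilon.$$
Since $X_0=0$, every $(\mu,x)\in\mathcal G$ satisfies
$$R(x)\le e^{L_2}\Pi_\lambda(x),\qquad R(x\mid\mu)\le e^{L_2}\Pi_{\mu^+}(x).\tag{18}$$

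Take a tester with $n'\le n_0-\eta n$ samples and error $\delta'$, and extend it by Lemma 1. Given counts with total at least $n'$, order the sample points uniformly at random and run the tester on the first $n'$ of them.

Conditionally on the total count, these points are independent samples from $P$ under $\Pi_\lambda$, and from $Q_\mu$ under $\Pi_{\mu^+}$. By (18),
$$R(\mathcal G)=R(\mathcal G,\text{reject})+R(\mathcal G,\text{accept})\le e^{L_2}\delta'+2e^{L_2}\delta'.$$
Thus eventually $\delta'\ge e^{-L_2-o(L)}\ge e^{-(1+\eta)L}$. ∎

## 6. Proof of Theorem 1

Let $K=\lceil\log_2L\rceil$, so that $2^K\le2L$. Run the procedure of Proposition 3 for $n=1,2,\dots$ until it succeeds. It succeeds by $n=\bar n$. Its tester has error at most $\delta$, so the number of samples it uses lies between $n^*$ and $\bar n+\sqrt{\bar n}$.

Fix $\eta\in(0,1/2)$, and let $L$ be large in terms of $\eta$ alone. Suppose that $n\ge2\eta L$ and $V_K(n)\le L+K+7$. By Lemma 2(c), there is a feasible configuration of size $(1-\eta)n$ with both costs at most
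$$L'=(1-\eta)(L+K+8).$$
Since $K=o(L)$, we have $(1+\eta)L'<L$. Also $(1-\eta)n\ge\eta L'$. Proposition 6 shows that every tester with at most $(1-\eta)^2n$ samples has error greater than $\delta$. Hence $n<(1-\eta)^{-2}n^*$.

It follows that
$$\bar n\le(1-\eta)^{-2}n^*+2\eta L+1.$$
We also have $n^*\le\bar n+\sqrt{\bar n}\le(1+\eta)\bar n+1/\eta$. The threshold on $L$ depends only on $\eta$, and $\eta$ is arbitrary. This proves both bounds in the theorem.

For the running time it suffices to have $\bar n\lesssim n^*+L$ for every $\delta\le1/3$. This follows from the first part of Section 7 and Theorem 2(a), neither of which uses Theorem 1. ∎

## 7. Proof of Theorem 2

We have $\Psi_{tn}\le t\Psi_n$ for $t\le1$. So if some $s$ satisfies $\sum p_is_i\ge\varepsilon$ and $\Psi_n(s)\lesssim L$, then $n\lesssim\Phi$. Taking $s=(1,\dots,1)$ shows that $\Phi\ge L$.

### Part (a): upper bound

Take $K$ as in (4), and suppose $V_K(n)\le L+K+7$. Choose a feasible configuration with $A+B\lesssim L$. Let $s_i$ be its deficits for $i\ge2$. Put $y=(\lambda_1-\mathbb E\mu_1)_+$ and $s_1=y/\lambda_1$.

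The constraint on $Y$ gives $\sum p_is_i\ge\varepsilon$. Lemma 4 gives $\sum_{i\ge2}\psi(\lambda_i,s_i)\lesssim L$.

Lemma 2(a) for coordinate $1$ gives $y^2\lesssim np_1L$. Since $\mathbb EM\ge n$, the other coordinates must make up the missing rate $y$. Lemma 2(a) for those coordinates gives $y\lesssim\sqrt{n(1-p_1)L}+L$. Together these bounds imply
$$\frac{np_1s_1^2}{1-p_1+s_1}=\frac{y^2}{np_1(1-p_1)+y}\lesssim L.$$
Thus $n\lesssim\Phi$. Hence $\bar n\lesssim\Phi$, and Proposition 3 gives $n^*+L\lesssim\Phi$.

### Part (a): lower bound

Now fix an absolute constant $K\ge\max(2,K_0(1/4))$. Suppose $\Psi_n(s)\le L$ and $\sum p_is_i\ge\varepsilon$. We must show that $n\lesssim n^*+L$. Put
$$\Lambda'=\sum_{2\le i\le K}\lambda_i,\qquad\Lambda=\sum_{i>K}\lambda_i,\qquad y=\sum_{1\le i\le K}\lambda_is_i.$$
The first term of $\Psi_n$ gives $\lambda_1s_1^2\le2L$ and $\lambda_1s_1\lesssim\sqrt{(\Lambda+\Lambda')L}+L$. By (5) and Cauchy–Schwarz, it follows that
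$$\sum_{1\le i\le K}\lambda_is_i^2\lesssim L,\qquad y\lesssim\sqrt{(\Lambda+\Lambda')L}+L.$$

We build a configuration whose heavy rates are deterministic, with $X_i\sim\Pi_{\mu_i}$ on the heavy coordinates. Let $C_1$ be a large absolute constant.

*If $\Lambda'\le\Lambda+C_1L$,* let $S$ contain all heavy coordinates, and set $\mu_i=\lambda_i(1-s_i)$ on $S$. This costs at most $\sum_{i\in S}\lambda_is_i^2\lesssim L$. Choose the other coordinates by Lemma 5, with the given $s_i$ and this $y$. They cost $O(L)$, because $y\lesssim\sqrt{\Lambda L}+L$.

*If $\Lambda'>\Lambda+C_1L$,* then $y\lesssim\sqrt{\Lambda'L}\le\Lambda'/\sqrt{C_1}$. For large $C_1$ this gives $y\le\Lambda'/K\le\lambda_2$. Take $S=\{2\}$, $\mu_2=\lambda_2-y$ and $\mu_1=\lambda_1+y$. Take $\mu_i=\lambda_i$ on the other heavy coordinates. This costs at most $2y^2/\lambda_2\lesssim L$. Choose the remaining coordinates by Lemma 5, with $0$ in place of $y$.

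In both cases, for an absolute constant $C_2\ge K$,
$$A,B\le C_2L,\qquad\mathbb EY\ge\varepsilon n,\qquad\mathbb EM=n,\qquad\mathbb EN=n-\mu_0\ge n-C_2L.$$
If $n<4C_2L$, we are done. Otherwise, apply Proposition 6 with $\eta=1/4$ and with $C_2L$ in place of $L$. It shows that every tester with at most $n/2$ samples has error greater than $\delta^{2C_2}$.

On the other hand, the majority of $j$ independent runs of an optimal tester has error at most $(4\delta(1-\delta))^{j/2}$. For a large enough absolute constant $j$, this is at most $\delta^{2C_2}$ for all $\delta\le1/3$. Thus $jn^*>n/2$. This proves part (a).

### Part (b)

Let $\Phi'$ be the infimum in part (b). Lemma 1 gives $n^*\gtrsim L$, so it suffices to show $\Phi\asymp\Phi'$. Define
$$g(s)=\int_0^s\frac{x^3\,dx}{(1-x^{3/2})^2}\asymp\frac{s^4}{1-s}.$$
For a given $\tau$, put $w_1=0$ and $w_i=(1+\sqrt{p_i/\tau})^{-2/3}$ for $i\ge2$. Put $t=\sum p_iw_i$, so that $d=\varepsilon-t$.

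Treating $p_i\le\tau$ and $p_i>\tau$ separately shows that $\sum_{i\ge2}p_i^2g(w_i)\asymp W(\tau)$. The function $g$ is convex, and $g'(w_i)=\tau/p_i$ for $i\geq2$. The tangent inequality therefore gives
$$\sum_{i\ge2}p_is_i\ge t\quad\Longrightarrow\quad\sum_{i\ge2}p_i^2g(s_i)\ge\sum_{i\ge2}p_i^2g(w_i)\asymp W(\tau).\tag{19}$$

**Proof that $\Phi\lesssim\Phi'$.** Suppose $\Psi_n(s)\le L$ and $\sum p_is_i\ge\varepsilon$. Fix $\tau$ with $d>0$. Let $I$ be the set of $i\ge2$ for which the second branch of $\psi(np_i,s_i)$ is the smaller one.

If $\sum_{i\in I}p_is_i\ge t$, apply (19) to the vector that equals $s$ on $I$ and is zero elsewhere. This gives $n^2W(\tau)\lesssim L$.

Otherwise, Cauchy–Schwarz and the bound on the first term of $\Psi_n$ give
$$d\le\sum_{i\notin I}p_is_i\lesssim\sqrt{(1-p_1)L/n}+L/n.$$
Hence $n\lesssim L(1-p_1+d)/d^2$. In both cases, $n$ is at most a constant times the expression in part (b).

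**Proof that $\Phi'\lesssim\Phi$.** Put $n=\Phi'/2$. The function $W$ increases continuously from $0$ to $\infty$, so we can choose $\tau$ with $n^2W(\tau)=L$. If $d\le0$, then $s=w$ satisfies $\sum p_is_i\ge\varepsilon$ and $\Psi_n(s)\lesssim L$, and we are done.

If $d>0$, the definition of $\Phi'$ gives $nd^2/(1-p_1+d)\le L$. Put $u=d/(1-t)$, so that $d\le u\le\min(0.99,\,100d)$. Let $s_i=w_i+u(1-w_i)$ for all $i\ge1$. Then $\sum p_is_i=\varepsilon$. By (6),
$$\Psi_n(s)\lesssim n^2W(\tau)+n(1-p_1)u^2+\frac{nu^2}{1-p_1+u}\lesssim L.$$
Thus $n\lesssim\Phi$, which completes the proof. ∎
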